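# Higher Chow groups with modulus and relative K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be an effective Cartier divisor on a smooth variety $X$ over any field. We identify the tower of Binda–Saito cycle complexes with modulus $mD$ with the tower of truncated relative motivic complexes of $(X,mD)$, integrally and in all weights. When $X$ is affine, or $D$ has simple normal crossing support, we construct the expected Atiyah–Hirzebruch spectral sequence from cycles with modulus to the pro-groups $\{K_n(X,mD)\}_m$. We deduce a Beilinson–Lichtenbaum theorem with modulus and answer a question of Gupta and Krishna on additive higher Chow groups.

## 1. Introduction

Let $X$ be a smooth variety over a field $k$ and $D$ an effective Cartier divisor. Put $\square^n=\mathbb A^n$, with faces defined by $y_i\in\{0,1\}$. An integral closed subset of $(X\setminus D)\times\square^n$ has *modulus $D$* if
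$$D\le\sum_i\{y_i=\infty\}$$
on the normalization of its closure in $X\times(\mathbb P^1)^n$.

The codimension $q$ cycles with modulus $D$ that meet all faces properly form, modulo degenerate cycles, the complex $z^q(X|D,\bullet)$ of Binda–Saito [BS]. Its homology is $\mathrm{CH}^q(X|D,n)$. Let $\mathbb Z(q)_{X|D}$ be the Zariski or Nisnevich sheafification of $z^q(-|D,\bullet)[-2q]$, with hypercohomology $H^i(X|D,\mathbb Z(q))$.

These groups were introduced to describe relative K-theory. The central expectation, going back to Bloch–Esnault [BE], is that they are the $E_2$-terms of a spectral sequence converging to relative K-groups; see [BS], [KP1, §1] and [GK, §1].

### Previous results

- **Degree zero.** Iwasa–Kai [IK2] proved that $\bigoplus_q\mathrm{CH}^q(X|D,0)$ agrees with $K_0(X,D)$ up to bounded torsion when $D$ has an affine neighbourhood.
- **Comparison maps.** Iwasa–Kai [IK1] constructed Chern classes. For a henselian discrete valuation ring over $\mathbb Q$, they showed that pro relative K-theory is, up to isogeny, a summand of the pro Chow groups. Binda [Bi] and Gupta–Krishna [GK] constructed cycle classes for zero-cycles.
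- **The Milnor range.** Rülling [Ru], Rülling–Saito [RS] and Gupta–Krishna [GK] compared cycles with modulus with de Rham–Witt forms, relative Milnor K-theory and the pro K-theory of truncated polynomial algebras.
- **Moving lemmas.** Kai–Miyazaki [KM] identified the pro Chow groups of affine pairs with Suslin homology with modulus. Kai [Ka2] removed the limit in the simplicial version.

Elmanto–Morrow [EM] constructed motivic complexes $\mathbb Z(q)^{\rm mot}$ of singular schemes by trace methods. They record the hoped-for comparison with cycles with modulus in [EM, §1.4].

### Results

Braces denote pro-objects indexed by $m\ge1$.

**Theorem A.** *Let $X$ be smooth and affine, and let $D$ be any effective Cartier divisor. There is a strongly convergent spectral sequence of pro-abelian groups*
$$E_2^{ij}=\{\mathrm{CH}^{-j}(X|mD,-i-j)\}\ \Longrightarrow\ \{K_{-i-j}(X,mD)\}\qquad(-i-j\ge0).$$
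*For every $n\ge0$,*
$$\{K_n(X,mD)_{\mathbb Q}\}\cong\bigoplus_{q=0}^{n+\dim X}\{\mathrm{CH}^q(X|mD,n)_{\mathbb Q}\}.$$

Let $\mathbb Z(q)^{\rm mot}_{X,D}$ be the sheaf $V\mapsto\operatorname{fib}\big(\mathbb Z(q)^{\rm mot}(V)\to\mathbb Z(q)^{\rm mot}(V\times_XD)\big)$.

**Theorem B.** *Let $X$ be smooth and let $D$ be any effective Cartier divisor. In both the Zariski and Nisnevich topologies there is a pro-equivalence*
$$\{\mathbb Z(q)_{X|mD}\}\simeq\{\tau^{\le q}\,\mathbb Z(q)^{\rm mot}_{X,mD}\}.$$
*If $D_{\rm red}$ has simple normal crossings, the truncation can be omitted. In that case*
$$\{H^i(X|mD,\mathbb Z(q))\}\cong\{H^i_{\rm mot}(X,mD;\mathbb Z(q))\}$$
*for all $i,q$, and there is a strongly convergent, rationally degenerate spectral sequence*
$$E_2^{ij}=\{H^{i-j}(X|mD,\mathbb Z(-j))\}\ \Longrightarrow\ \{K_{-i-j}(X,mD)\}.$$

In the normal crossing case the Zariski and Nisnevich pro-groups therefore agree. If $X$ is also proper, they depend only on $X\setminus D$, by pro cdh descent [EM].

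The next statement holds for a fixed divisor.

**Corollary C.** *Let $\ell$ be an integer invertible in $k$. Let $j:X\setminus D\to X$ be the inclusion and $\pi$ the map from the étale site to the Zariski or Nisnevich site. Then*
$$\mathbb Z(q)_{X|D}/\ell\simeq\tau^{\le q}R\pi_*\,j_!\,\mu_\ell^{\otimes q}.$$

The additive higher Chow groups are $\mathrm{TCH}^q(R,n;m-1)=\mathrm{CH}^q(\mathbb A^1_R|m\{0\},n-1)$. The following answers [GK, Question 1.6], which was open for $q<n$.

**Corollary D.** *Let $R$ be a regular semilocal ring, essentially of finite type over a perfect field. Then $\{\mathrm{TCH}^q(R,n;m)\}=0$ whenever $n\ne q$.*

### Method

Up to multiplying $D$, a cycle has modulus exactly when it avoids a certain tube around $D$. The main geometric step is a localization theorem for these tubes (§4). It follows the subdivision strategy of Bloch and Levine [Bl, Le1].

The difficulty is that subdivision uses polynomial maps of unbounded degree, while the degree estimate of [KM] loses a factor of the modulus that grows with the degree. We confine all maps of high degree to a collar whose width vanishes to high order along $D$. Moves that are small along $D$ also occur in [Ka1].

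The simplicial tubes come from a resolution of the coordinate ring of $mD$, which allows us to compute their K-theory and motivic cohomology (§§5–6). This resolution uses the simplices of growing radius of Kerz–Saito–Tamme [KST]; see also [BE].

## 2. Preliminaries

In §§2–5, $X=\operatorname{Spec}A$, the ideal of $D$ is $I$, and $U=X\setminus D$. Fix $q\ge0$.

A map of towers is a *pro-equivalence* if it induces an isomorphism of pro-objects on each homology. We use the same word for zigzags of such maps. All constructions are presheaves on affine étale $X$-schemes, and pro-objects are taken in presheaves. Our pro-equivalences therefore survive sheafification and localization.

Cubical complexes and their totalizations are taken modulo degenerate elements. The differential is $\sum(-1)^{i-1}(\partial_i^1-\partial_i^0)$.

### 2.1. Motivic cohomology of smooth schemes

Let $E$ be a presheaf of complexes on smooth $k$-schemes representing $R\Gamma(-,\mathbb Z(q))[2q]$, extended to limits by continuity. It is $\mathbb A^1$-invariant, satisfies Zariski descent and has transfers. We use two standard facts.

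**(E1)** For $W\subset Y$ closed, the complex with supports $E_W(Y)$ has homology $\mathrm{CH}_{\dim Y-q}(W,*)$ [Bl, Vo]. It is thus connective. If $\operatorname{codim}W\ge q$, it is the group of codimension $q$ cycles supported on $W$, placed in degree zero, compatibly with pullback.

This gives a cycle class map $\mathrm{cl}$ from cycles to $E$. It is natural in any diagram of smooth schemes with families of supports of codimension $\ge q$.

**(E2)** Let $Y$ be smooth and affine, and let $\mathcal C$ be a finite set of smooth closed subschemes. Let $z^q_{\mathcal C}(Y,\Delta^\bullet)$ be Bloch's simplicial complex of cycles in good position with respect to $\mathcal C$. Then
$$\mathrm{cl}:z^q_{\mathcal C}(Y,\Delta^\bullet)\to|E(Y\times\Delta^\bullet)|\simeq E(Y)$$
is a quasi-isomorphism.

Fact (E2) combines Chow's moving lemma [Le2] with Levine's identification of the homotopy coniveau and slice towers [Le3], applied to the $q$-effective spectrum $\Sigma^{2q,q}H\mathbb Z$. Imperfect fields are covered by passing to the limit from the prime field.

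We also use the following consequence of the theorem on fibre dimensions.

**(G)** Let $k$ be infinite, $\Lambda$ an affine space and $\theta:Y\times\Lambda\to Y'$ a flat map of varieties. If $\Sigma\subset Y'$ is constructible of codimension $\ge q$, then $\theta_\lambda^{-1}(\Sigma)$ has codimension $\ge q$ for general $\lambda\in\Lambda(k)$.

### 2.2. Tubes

For an affine space $Y$ over $k$, put
$$R_m(Y)=\sum_{d\ge0}I^{md}\otimes\mathcal O(Y)_{\deg\le d}\ \subset\ A\otimes\mathcal O(Y).$$
If $I=(f)$, then $R_m(\square^n)=A[f^my_1,\dots,f^my_n]$. In general $\operatorname{Spec}R_m(Y)$ is an affine bundle over $X$ that restricts to $U\times Y$ over $U$.

Let $\Phi_m(Y)$ be the family of closed subsets of $U\times Y$ on which some element of $1+IR_m(Y)$ vanishes. The *tube* $T_m(Y)$ is the localization of the affine scheme $U\times Y$ at $1+IR_m(Y)$. A closed subset misses $T_m(Y)$ exactly when it belongs to $\Phi_m(Y)$. The tubes increase with $m$.

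**Lemma 2.1.** *Let $V\subset U\times\square^n$ be integral and closed. If $V\in\Phi_m(\square^n)$, then $V$ has modulus $mD$. If $V$ has modulus $(nm+1)D$, then $V\in\Phi_m(\square^n)$.*

*Proof.* Consider valuations $v$ of $k(V)$ with centre on $D$, and let $f$ be a local equation of $D$ at the centre.

Suppose $V\in\Phi_m$. If $v(f^my_i)\ge0$ for all $i$, then $v$ is positive on $IR_m$. This is impossible, since an element of $IR_m$ equals $-1$ on $V$. Hence $-v(y_i)>mv(f)$ for some $i$, which gives modulus $mD$.

Suppose $V\notin\Phi_m$. Then $I$ generates a proper ideal in the image of $R_m$ in $k(V)$. So some valuation is nonnegative on $R_m$ and positive on $I$. It has a centre on the normalized closure of $V$, and
$$\sum_i\max(0,-v(y_i))\le nm\,v(f).$$
This rules out modulus $(nm+1)D$. ∎

An $X$-morphism $\psi:X\times Y'\to X\times Y$ has *weight $\le d$ at level $m$* if its coordinates satisfy $I^{dm}\psi_i\subset R_m(Y')$. Then $\psi^*R_M(Y)\subset R_m(Y')$ for $M\ge dm$, and so
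$$\psi(T_m(Y'))\subset T_M(Y).\tag{2.1}$$
A map of degree $\le d$ has weight $\le d$. This is our form of the degree estimate of [KM].

Call a constructible set *good* if it meets every face, including the whole space, in codimension $\ge q$ in that face. Let $Z(n)$ and $Z^T_m(n)$ be the groups of codimension $q$ cycles with good support on $U\times\square^n$ and $T_m(\square^n)$. Restriction gives an exact sequence of cubical groups
$$0\to Z_m^\Phi\to Z\to Z_m^T\to Q_m\to0,\tag{2.2}$$
which defines its outer terms. By Lemma 2.1,
$$\{Z^\Phi_m(\bullet)\}\to\{z^q(X|mD,\bullet)\}\quad\text{is a pro-equivalence.}\tag{2.3}$$

## 3. Cycles on tubes

**Proposition 3.1.** *If $k$ is infinite, the cycle class maps*
$$Z(\bullet)\to\operatorname{Tot}E(U\times\square^\bullet),\qquad Z_m^T(\bullet)\to\operatorname{Tot}E(T_m(\square^\bullet))$$
*are quasi-isomorphisms.*

*Proof.* Write $T^a$ for either $U\times\square^a$ or $T_m(\square^a)$. Let $Z(a,c)$ be the group of codimension $q$ cycles on $T^a\times\Delta^c$ that are good for all products of faces. Consider the square
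$$\begin{array}{ccc}Z(\bullet,0)&\to&\operatorname{Tot}E(T^\bullet)\\ \downarrow&&\downarrow\\ \operatorname{Tot}Z(\bullet,\bullet)&\to&\operatorname{Tot}E(T^\bullet\times\Delta^\bullet).\end{array}$$
The right map is a quasi-isomorphism by homotopy invariance. The bottom map is one by (E2), since $T^a$ is a filtered intersection of smooth affine open subschemes.

It remains to show that $\mathrm{pr}^*:Z(\bullet,0)\to Z(\bullet,c)$ is a quasi-isomorphism for each $c$. Restriction to a vertex is a left inverse. For $\lambda\in\Delta^c(k)$, define
$$h_\lambda:T^{a+1}\times\Delta^c\to T^a\times\Delta^c,\qquad(x,s,y,w)\mapsto(x,y,(1-s)w+s\lambda).$$
Let $\xi\in Z(a,c)$ represent a homology class.

The set $h_\lambda^{-1}|\xi|$ is good for general $\lambda$. On $s=0$ this holds by hypothesis. On the part $s\ne0$ of any face, the family $h_\lambda$ is flat over the product of $\Delta^c$ with the corresponding face of $T^a$, so (G) applies.

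The boundary of $h_\lambda^*\xi$ is $\mathrm{pr}^*(\xi|_{w=\lambda})-\xi$, modulo degenerate cycles. Thus $\mathrm{pr}^*$ is surjective on homology. ∎

## 4. The localization theorem

**Theorem 4.1.** *If $k$ is infinite, then $\{H_nQ_m(\bullet)\}=0$ for every $n$.*

The proof occupies this section.

### Step 1. Normalization

The operation $y*y'=1-(1-y)(1-y')$ makes $\mathbb A^1$ a monoid with unit $0$ and absorbing element $1$. Multiplying two adjacent coordinates of a cube maps each face flatly onto a face. By (2.1), these maps act on the pro-objects $\{Q_m(n)\}$.

Together with the faces $\partial_i^0$, they make $\bigcap_i\ker\partial_i^1$ an augmented simplicial object. Its chain complex is, up to sign, the nondegenerate cubical complex. By Dold–Kan normalization, the pro-object of elements with all faces zero surjects onto $\{H_nQ_m\}$.

It therefore suffices to prove the following statement.

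> Let $M=(n+2)m$. Suppose that each facet of $\xi\in Z^T_M(n)$ is the restriction of a cycle in $Z(n-1)$. Then $\xi$ is a boundary in $Q_m(\bullet)$.

Let $\Xi=\{1,\dots,n\}\times\{0,1\}$ index the facets, and let $\eta_s$, for $s\in\Xi$, be the cycles just mentioned. Let $V$ be the closure of $|\xi|$ in $U\times\square^n$. Choose $W\in\Phi_M(\square^n)$ such that $V\setminus W$ is good. Then
$$\Sigma=(V\setminus W)\cup\bigcup_s|\eta_s|\ \subset\ U\times\square^n$$
is good.

### Step 2. Admissible singular cubes

Call an $X$-morphism $\psi:X\times\square^a\to X\times\square^n$ *admissible* if:

1. the set $\psi^{-1}(\Sigma)$ is good;
2. on each $b$-dimensional face, $\psi$ has weight $\le b+1$ at level $m$.

Faces of admissible cubes are admissible, and so are the inclusions of faces of $\square^n$. For a face $F\subset\square^n$, let $C(F)$ be the cubical chain complex generated by admissible cubes with image in $X\times F$. Put
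$$\overline C=C(\square^n)\Big/\sum_{F\ne\square^n}C(F).$$

For $a\le n+1$, (2.1) and condition 1 show that $\psi^*\xi\in Z_m^T(a)$ is defined. If $\psi$ factors through the facet $s$, this cycle is the restriction of $\psi^*\eta_s\in Z(a)$. Hence $\psi\mapsto\psi^*\xi$ is a chain map
$$\overline C\to Q_m(\bullet)\quad\text{in degrees }\le n+1.\tag{4.1}$$
We must show that it kills the homology class of the identity cube.

**Lemma 4.2.** *The augmentation $C(F)\to\mathbb Z$ is a quasi-isomorphism.*

*Proof.* For $\lambda\in F(k)$, the cone on $\psi$ is
$$c_\lambda\psi(s,z)=(1-s)\psi(z)+s\lambda.$$
Coning raises the dimension by one and the weight by at most one, so it preserves condition 2.

It preserves condition 1 for general $\lambda$. On $s=0$ there is nothing to check, and on $s\ne0$ we apply (G) with target $U\times F$. One $\lambda$ works for any finite set of cubes. Finally,
$$dc_\lambda\psi+c_\lambda d\psi=\mathrm{const}_\lambda-\psi,$$
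and constant cubes of positive dimension are degenerate. ∎

### Step 3. Toric degenerations of $V$

Put $\ell_{(i,0)}=y_i$ and $\ell_{(i,1)}=1-y_i$. For a face $G$, let $\Xi_G$ be the set of facets containing $G$. The functions $\ell_s$, for $s\in\Xi_G$, and the remaining coordinates identify $\square^n$ with $\mathbb A^{\Xi_G}\times G$. So the torus $\mathbb G_m^{\Xi_G}$ acts on $U\times\square^n$.

For a tuple $v=(v_1,\dots,v_a)$ in $\mathbb N^{\Xi_G}\subset\mathbb N^\Xi$ and $z\in\mathbb A^a$, write
$$z^v=\Big(\prod_jz_j^{v_{j,s}}\Big)_{s\in\Xi_G}.$$
The next lemma uses the Hilbert scheme argument familiar from tropical compactifications [Te].

**Lemma 4.3.** *There is a finite set $\mathcal H$ of integral linear forms on $\mathbb R^\Xi$ with the following property. Let $G$ be a face and $v$ a tuple in $\mathbb N^{\Xi_G}$ on which no form in $\mathcal H$ takes both positive and negative values. Then there is a closed subset*
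$$\widetilde V\subset U\times\square^n\times\mathbb A^a$$
*whose fibre over $z\in\mathbb G_m^a$ is $z^{-v}V$, and all of whose fibres over $\mathbb A^a$ have codimension $\ge q$.*

*Proof.* Fix $G$, and take the closure of $V$ in $\overline{U\times G}\times(\mathbb P^1)^{\Xi_G}$, where $\overline{U\times G}$ is a projective compactification. Embed the relevant Hilbert scheme equivariantly in the projectivization of a representation of the torus. Write the point defined by this closure as $[\sum_wh_w]$, with $h_w\ne0$ of weight $w$. Let $\mathcal H$ consist of all differences $w-w'$, for all $G$.

Given $v$, choose $w_0$ maximizing $\langle w,\sum_jv_j\rangle$. The sign condition gives $\langle w_0-w,v_j\rangle\ge0$ for all $w$ and $j$. Therefore
$$z\longmapsto\Big[\sum_w\prod_jz_j^{\langle w_0-w,v_j\rangle}\,h_w\Big]$$
extends the orbit map to a morphism from $\mathbb A^a$ to the Hilbert scheme. Restrict the resulting flat family to $U\times\square^n$. ∎

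Call a tuple *fine* if it satisfies this sign condition.

Let $\mathcal L_G$ be the complex freely generated in degree $a\ge0$ by the $a$-tuples of nonzero vectors in $\mathbb N^{\Xi_G}$. Its differential is the alternating sum of omissions. Let $\mathcal L'_G$ be the subcomplex spanned by fine tuples. For $G=\square^n$, both complexes are $\mathbb Z$.

For every other $G$, both are acyclic. Indeed, $\mathcal L_G$ is the augmented ordered chain complex of a full simplex on a nonempty vertex set. The forms in $\mathcal H$ cut $\mathbb R_{\ge0}^{\Xi_G}$ into closed rational cones, and a tuple is fine exactly when it lies in one cone. Thus $\mathcal L'_G$ comes from a union of full simplices. This cover has the same nerve as the corresponding convex cover of the standard simplex in $\mathbb R^{\Xi_G}$. The nerve theorem gives acyclicity.

Using the cellular boundary of the faces $G$ and the tensor product differential, form
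$$\mathcal K'=\bigoplus_G\mathcal L'_G\otimes[G]\ \subset\ \mathcal K=\bigoplus_G\mathcal L_G\otimes[G].$$
These are complexes because $\Xi_G$ grows when $G$ shrinks. Filtering by $\dim G$ shows that
$$\mathcal K'\to\mathcal K\quad\text{is a quasi-isomorphism.}\tag{4.2}$$

### Step 4. Collars

Given $\epsilon=(\epsilon_s)\in A^\Xi$, associate to a generator $v\otimes[G]$ the singular cube
$$\psi_{v,G}:X\times\square^a\times G\to X\times\square^n,\qquad(x,z,u)\mapsto(x,y),$$
defined by
$$\ell_s(y)=\epsilon_s\prod_jz_j^{v_{j,s}}\quad(s\in\Xi_G),$$
$$y_i=(1-u_i)\epsilon_{(i,0)}+u_i(1-\epsilon_{(i,1)})\quad(u_i\text{ a coordinate of }G).$$

Setting $z_j=1$ omits $v_j$. Setting $u_i=0$ or $1$ replaces $G$ by the corresponding facet of $G$. Setting $z_j=0$ gives a map into a proper face of $\square^n$, since $v_j\ne0$. So, on any subcomplex of $\mathcal K$ whose cubes are admissible, we obtain a chain map $\Psi$ to $\overline C$.

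**Lemma 4.4.** *Given finitely many generators $v\otimes[G]$ of degree $\le n+1$, one can choose $\epsilon$ so that:*

1. *every $\psi_{v,G}$ is admissible;*
2. *if $v$ is fine, then $\psi_{v,G}^*\xi$ is zero in $Q_m$.*

*Proof.* Choose $e$ at least $m$ times the degree of every monomial that occurs. Let $\Lambda\subset I^e$ be a finite-dimensional $k$-subspace generating $I^e$. We take $\epsilon\in\Lambda^\Xi$ general.

Each term $\epsilon_s\prod_jz_j^{v_{j,s}}$ belongs to $R_m$. Hence every $\psi_{v,G}$ has weight $\le1$, regardless of its degree.

To check that $\psi_{v,G}^{-1}(\Sigma)$ is good, it suffices to work on the interior of each face of $\square^a\times G$. On such an interior, each monomial is either identically zero or invertible. Let $F\subset\square^n$ be the face defined by those $\ell_s$ whose monomials vanish.

At every $x\in U$, some element of $\Lambda$ is nonzero. Also, $u_i$ and $1-u_i$ never vanish together. Thus, for fixed $(x,z,u)$, the map $\epsilon\mapsto\psi_{v,G}(x,z,u)$ is affine-linear and onto $F$. The family is therefore smooth over $U\times F$, and (G) proves the first assertion.

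Now let $v$ be fine, and take $\widetilde V$ from Lemma 4.3. Define
$$\theta(x,z,u)=(\psi_{\emptyset,G}(x,u),\,z)\in U\times\square^n\times\mathbb A^a.$$
Since $\psi_{v,G}=z^v\cdot\psi_{\emptyset,G}$, the sets $\psi_{v,G}^{-1}(V)$ and $\theta^{-1}(\widetilde V)$ agree where all $z_j\ne0$. The cycle $\psi_{v,G}^*\xi$ is good, so it has no component in any facet $z_j=0$. Its closure therefore lies in $\theta^{-1}(\widetilde V)$.

On a face $H\times G'\subset\square^a\times G$, the family of maps $\theta$ is smooth over $U\times\square^n\times H$, by the same linearity argument. The restriction of $\widetilde V$ to this target has codimension $\ge q$, by Lemma 4.3. So (G) shows that $\theta^{-1}(\widetilde V)$ is good.

Thus $\psi_{v,G}^*\xi$ extends to a good cycle on $U\times\square^a\times G$, which proves the second assertion. ∎

### Step 5. Conclusion

Let $\beta(G)$ be the tuple of standard basis vectors of $\mathbb N^{\Xi_G}$, in the order of the coordinates. The $3^n$ cubes $\psi_{\beta(G),G}$ form the subdivision obtained by cutting the $i$-th interval at $\epsilon_{(i,0)}$ and $1-\epsilon_{(i,1)}$. Their parametrizations agree on common faces.

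The cellular complex of this subdivision, modulo the boundary, is the subcomplex of $\mathcal K$ spanned by the $v\otimes[G]$ with $v$ a subtuple of $\beta(G)$. Its fundamental class is a cycle
$$\zeta=\sum_G\pm\,\beta(G)\otimes[G]\in\mathcal K_n,$$
which does not depend on $\epsilon$. By (4.2), write
$$\zeta=\zeta'+d\gamma,\qquad\zeta'\in\mathcal K'_n,\quad\gamma\in\mathcal K_{n+1}.$$
Now choose $\epsilon$ by Lemma 4.4 for the generators occurring in $\zeta$, $\zeta'$ and $\gamma$.

There are two chain maps from the cellular complex of the cube to $C(\square^n)$. One sends a face to its inclusion, and the other sends it to its subdivision. Both preserve the augmentation and carry each face $F$ into $C(F)$. By Lemma 4.2 and the acyclic carrier theorem, they are homotopic through a homotopy that carries each $F$ into $C(F)$. Hence, in $H_n(\overline C)$,
$$[\mathrm{id}]=[\Psi\zeta]=[\Psi\zeta'].$$
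The map (4.1) kills $\Psi\zeta'$ by Lemma 4.4(2). This proves Theorem 4.1. ∎

## 5. A resolution of $mD$, and the proof of Theorem A

Let $t_0,\dots,t_b$ be the barycentric coordinates of $\Delta^b$. In $R_m(\Delta^b)$, let $\mathfrak x_i$ be the ideal generated by $I^mt_i$. Put
$$J_{m,b}=\sum_i\mathfrak x_i,\qquad P_{m,b}=(1+J_{m,b})^{-1}R_m(\Delta^b),\qquad B_m=A/I^m.$$
Then $P_{m,\bullet}\to B_m$ is an augmented simplicial $A$-algebra. Where $I=(f)$, setting $x_i=f^mt_i$ gives
$$R_m(\Delta^b)=A[x_0,\dots,x_b]\big/\big(\textstyle\sum_ix_i-f^m\big).\tag{5.1}$$

**Theorem 5.1.** *Over any field $k$ there is a natural pro-equivalence*
$$\{z^q(X|mD,\bullet)\}\simeq\big\{\operatorname{fib}\big(E(A)\to|E(P_{m,\bullet})|\big)\big\}.$$

*Proof.* Put $E_m(Y)=\operatorname{fib}\big(E(U\times Y)\to E(T_m(Y))\big)$. This is cohomology with supports in $\Phi_m(Y)$, and it is connective by (E1).

*From cycles to supports.* We claim that
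$$\{Z_m^\Phi(\bullet)\}\to\{\operatorname{Tot}E_m(\square^\bullet)\}$$
is a pro-equivalence. For $k$ infinite, this follows from (2.2), Proposition 3.1 and Theorem 4.1.

For $k$ finite, apply the infinite case to the $\mathbb Z_2$- and $\mathbb Z_3$-extensions of $k$. By (E1), both sides are formed from $E$ with supports, and the support families are stable under pullback and image along finite field extensions. The cone therefore has transfers and commutes with these increasing unions of fields. In the image of a sufficiently long transition map, each homology class of the cone is killed by a power of $2$ and by a power of $3$. So it is zero.

*From cubes to simplices.* By (2.1), $Y\mapsto\{H_jE_m(Y)\}$ is a contravariant functor on affine spaces and all polynomial maps. For any such functor $\mathcal F$ with values in an abelian category, the usual prism homotopies give
$$\mathcal F(\Delta^\bullet)\simeq\mathcal F(Y\times\Delta^\bullet),\qquad\mathcal F(\square^\bullet)\simeq\mathcal F(\square^\bullet\times Y).$$
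Since the $E_m$ are connective, the spectral sequences of the total complexes give pro-equivalences
$$\{\operatorname{Tot}E_m(\square^\bullet)\}\to\{\operatorname{Tot}E_m(\square^\bullet\times\Delta^\bullet)\}\leftarrow\{|E_m(\Delta^\bullet)|\}.$$

*Excision.* Put $P'_{m,b}=(1+IR_m(\Delta^b))^{-1}R_m(\Delta^b)$. The zero set in $\operatorname{Spec}R_m(\Delta^b)$ of an element of $1+IR_m(\Delta^b)$ lies over $U$. Excision and homotopy invariance therefore give
$$E_m(\Delta^b)\simeq\operatorname{fib}\big(E(A)\to E(P'_{m,b})\big).$$

Elements of $1+IR_m(\Delta^b)$ become units in $B_m$, and $J_{m+1,b}\subset IR_m(\Delta^b)$. So there are maps $P_{m+1,\bullet}\to P'_{m,\bullet}\to P_{m,\bullet}$, which identify the two pro-simplicial rings. Together with (2.3), this proves the theorem. ∎

The following criterion is of the kind used in [FS].

**Lemma 5.2.** *Let $G_\bullet\to G_{-1}$ be an augmented simplicial object in complexes. Let $G^{(b)}$ be the total fibre of the $(b+1)$-cube formed by $G_b$ and its faces, including $G_{-1}$. If the $G^{(b)}$ have no cohomology above a fixed degree, then $|G_\bullet|\simeq G_{-1}$.*

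*Proof.* The $b$-skeleton of $|G_\bullet|$ is the colimit of the punctured cube [Lu, Lemma 1.2.4.17]. Its fibre over $G_{-1}$ is therefore $G^{(b)}[b]$. The colimit of these fibres is zero. ∎

The cube of faces of $P_{m,b}$ consists of its quotients by sums of the $\mathfrak x_i$. By (5.1), the $x_i$ locally form a regular sequence in any order. The total fibre is thus the ideal $\prod_i\mathfrak x_i$, in degree zero. By Lemma 5.2, $P_{m,\bullet}\to B_m$ is a simplicial resolution.

**Lemma 5.3.** *The map $|K(P_{m,\bullet})|\to K(B_m)$ is an isomorphism on $\pi_n$ for $n\ge1$. It identifies $\pi_0$ with the image of $K_0(A)$.*

*Proof.* The kernel of $P_{m,b}\to B_m$ lies in the Jacobson radical. So $GL_r(P_{m,\bullet})$ is the preimage of $GL_r(B_m)$ in the simplicial ring of matrices, and is a resolution of $GL_r(B_m)$.

It follows that $|BGL(P_{m,\bullet})^+|\to BGL(B_m)^+$ is a homology equivalence of connected infinite loop spaces. Hence it is an equivalence.

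The map $K_0(P_{m,b})\to K_0(B_m)$ is injective because the kernel is radical. The map $K_0(A)=K_0(R_m(\Delta^b))\to K_0(P_{m,b})$ is surjective by regularity. So $K_0(P_{m,\bullet})$ is constant, with the stated value. ∎

**Proof of Theorem A.** By Lemma 5.3,
$$\operatorname{fib}\big(K(A)\to|K(P_{m,\bullet})|\big)\simeq\tau_{\ge0}K(X,mD).$$
The K-theory of a smooth scheme $Y$ has a natural motivic filtration [FS, Le3]. Its $q$-th graded piece is $E(Y)$, its $q$-th stage is $(q-\dim Y)$-connective, and it splits naturally after tensoring with $\mathbb Q$.

Apply this filtration to $A$ and to $P_{m,\bullet}$. Since $\dim P_{m,b}\le\dim X+b$, the $q$-th stage on the fibre is $(q-\dim X-1)$-connective, for every $m$. The resulting spectral sequences converge strongly and uniformly in $m$. Theorem 5.1 identifies the tower of $E_2$-terms, and the rational splitting gives the last assertion. ∎

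## 6. Proof of Theorem B

### 6.1. Motivic cohomology of singular rings

Let $L$ be the left Kan extension of $\mathbb Z(q)$ from smooth algebras over the prime field, and put
$$N=\operatorname{cofib}\big(L\to\mathbb Z(q)^{\rm mot}\big).$$

For $\ell$ invertible in $k$, put $\Gamma_\ell=R\Gamma_{\text{ét}}(-,\mu_\ell^{\otimes q})$.

In characteristic $p$, let $\Gamma_p=\mathbb F_p(q)^{\rm syn}$. It is the left Kan extension from polynomial algebras of the complex
$$\Omega^q\xrightarrow{\,1-C^{-1}\,}\Omega^q/d\Omega^{q-1},\tag{6.1}$$
placed in degrees $q$ and $q+1$ [AMMN, §5]. It commutes with simplicial resolutions and equals (6.1) on ind-smooth algebras. For any ring, let $\nu$ and $\widetilde\nu$ be the kernel and cokernel of (6.1). Then $\tau^{>q}\Gamma_p=\widetilde\nu[-q-1]$.

We use the following results of Elmanto–Morrow [EM]; for the rational splitting, see also [Bo].

**(M1)** The $\mathbb Z(q)^{\rm mot}$ are finitary Nisnevich sheaves extending classical motivic cohomology. The $\mathbb Z(q)^{\rm mot}[2q]$ are the graded pieces of a natural filtration on K-theory, which splits naturally after tensoring with $\mathbb Q$. On Noetherian schemes of dimension $d$, its $q$-th stage is $(q-d)$-connective.

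**(M2)** For a local ring $S$, one has $L(S)=\tau^{\le q}\mathbb Z(q)^{\rm mot}(S)$. Its $H^q$ is improved Milnor K-theory, which is generated by symbols [Ke].

**(M3)** For $\ell$ invertible, $\mathbb Z(q)^{\rm mot}/\ell$ is a cdh sheaf. In characteristic $p$, so is the fibre of $\mathbb Z(q)^{\rm mot}/p\to\Gamma_p$.

**(M4)** In characteristic zero, $\mathbb Z(q)^{\rm mot}$ and $\mathrm L\Omega^{<q}_{-/\mathbb Q}[-1]$ have the same relative theory for nilpotent ideals.

Connective K-theory is left Kan extended from smooth algebras, by Bhatt–Lurie [EHKSY, Appendix A]. With (M1), this gives:

**(M5)** $L_{\mathbb Q}[2q]$ is a natural summand of $\tau_{\ge0}K_{\mathbb Q}$, and $N_{\mathbb Q}[2q]$ is a natural summand of $\tau_{<0}K_{\mathbb Q}$.

The functor $L$ is computed by simplicial resolutions by ind-smooth algebras with *henselian* kernels [EM, §1.3]. The kernels in $P_{m,\bullet}$ are only radical, so an additional argument is needed.

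Let $\mathcal A$ be the class of local $k$-algebras. If $k$ is infinite and $q\ge1$, include also the semilocal $k$-algebras; these are needed only for Corollary D.

**Lemma 6.1.** *Let $S\in\mathcal A$. Then $L(S)/\ell\simeq\tau^{\le q}\Gamma_\ell(S)$, for $\ell$ invertible and for $\ell=p$. The groups $H^q_{\text{ét}}(S,\mu_\ell^{\otimes q})$, for $\ell$ invertible, and $\nu(S)$ are generated by symbols of units.*

*Proof.* For ind-smooth $S$, these statements follow from the Beilinson–Lichtenbaum theorem [Vo], Geisser–Levine [GL] and Kerz [Ke].

In general, choose a resolution $S_\bullet\to S$ by ind-smooth $k$-algebras with henselian kernels. Its terms lie in $\mathcal A$. For $\ell$ invertible, $\Gamma_\ell(S_b)\simeq\Gamma_\ell(S)$ by Gabber [Ga]. In characteristic $p$, one has $\widetilde\nu(S_b)=\widetilde\nu(S)$, and $\nu(S_0)\to\nu(S)$ is surjective [CMM, §4]. The statements for $S$ follow by taking realizations. ∎

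### 6.2. Closed covers

Call a functor $G$ *excisive* if
$$G(S)\simeq G(S/\mathfrak a)\times_{G(S/(\mathfrak a+\mathfrak b))}G(S/\mathfrak b)$$
whenever $S\in\mathcal A$ is Noetherian, $\mathfrak a,\mathfrak b$ lie in its Jacobson radical, and $\mathfrak{ab}$ is nilpotent. The fibre product is a homotopy fibre product.

Taking $\mathfrak a=\mathfrak b$ shows that $G$ is nil-invariant. Induction then gives, for ideals $\mathfrak a_i$ in the radical,
$$G\Big(S\big/\prod_i\mathfrak a_i\Big)\simeq\operatorname*{holim}_{T\ne\emptyset}G\Big(S\big/\sum_{i\in T}\mathfrak a_i\Big).\tag{6.2}$$

**Lemma 6.2.** *The functor $L/\ell$ is excisive for $\ell$ invertible. In characteristic $p$, so is $\widetilde\nu$.*

*Proof.* Étale cohomology satisfies Mayer–Vietoris for closed covers. Units lift along surjections of semilocal rings, so by Lemma 6.1 these surjections induce surjections on $H^q\Gamma_\ell$. Mayer–Vietoris therefore survives the truncation $\tau^{\le q}$.

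For $\widetilde\nu$, a filtered colimit argument reduces us to $S$ essentially of finite type over an $F$-finite subfield of $k$, chosen infinite if $k$ is. Since $\widetilde\nu$ is nil-invariant, we may replace $\mathfrak a,\mathfrak b$ by ideals with the same radicals.

Let $M$ be either term of (6.1) for $S$, regarded as a finite $S$-module through Frobenius. The corresponding term for $S/\mathfrak c^{[p]}$ is $M/\mathfrak cM$, because $d$ kills $p$-th powers.

After taking powers of the ideals, we have $\mathfrak{ab}=0$. By Artin–Rees, a further power of $\mathfrak a$ gives $\mathfrak aM\cap\mathfrak bM=0$ for both modules $M$. Then
$$0\to M\to M/\mathfrak aM\oplus M/\mathfrak bM\to M/(\mathfrak a+\mathfrak b)M\to0$$
is exact.

Apply the snake lemma to (6.1). The connecting map vanishes, since $\nu$ preserves surjections by Lemma 6.1. This gives the short exact sequence for $\widetilde\nu$ and the ideals $\mathfrak a^{[p]},\mathfrak b^{[p]}$, as required. ∎

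We now allow $A$ to be a localization or a henselization of a smooth algebra. Section 5 applies by continuity.

**Proposition 6.3.** *If $B_m\in\mathcal A$ and $K_0(A)\to K_0(B_m)$ is surjective, then*
$$|L(P_{m,\bullet})|\simeq L(B_m).$$

*Proof.* It suffices to check this rationally and modulo every prime. Rationally, it follows from Lemma 5.3 and (M5).

The rings $P_{m,b}$ lie in $\mathcal A$. Let $G$ be an excisive functor with cohomology in degrees $\le c$. By (6.2), the total fibre of the cube of faces of $G(P_{m,b})$ is
$$\operatorname{fib}\Big(G(P_{m,b})\to G\big(P_{m,b}/\textstyle\prod_i\mathfrak x_i\big)\Big).$$
This lies in degrees $\le c+1$. So Lemma 5.2 gives $|G(P_{m,\bullet})|\simeq G(B_m)$.

Taking $G=L/\ell$ settles the invertible primes. For the prime $p$, use the fibre sequence
$$L/p\to\Gamma_p\to\widetilde\nu[-q-1].$$
The middle term commutes with all simplicial resolutions, and the last term is excisive. ∎

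**Proposition 6.4.** *The functor $N$ is excisive on local rings, and nil-invariant on all Noetherian rings in $\mathcal A$.*

*Proof.* Negative K-theory is nil-invariant. Bass's Mayer–Vietoris sequence shows that it is excisive on local rings, since their $K_0$ is $\mathbb Z$. By (M5), this handles $N_{\mathbb Q}$.

Cdh sheaves are excisive. So $N/\ell$ is excisive for $\ell$ invertible, by (M3) and Lemma 6.2. In characteristic $p$, the same two results apply to the fibre sequence
$$N/p\to\widetilde\nu[-q-1]\to\operatorname{cofib}\big(\mathbb Z(q)^{\rm mot}/p\to\Gamma_p\big).\qquad∎$$

**Proof of Theorem B.** Sheafify Theorem 5.1 and use the natural maps
$$|L(P_{m,\bullet})|\to L(B_m)\to\mathbb Z(q)^{\rm mot}(B_m).$$
We examine them on stalks, for each $m$. Away from $D$ all three terms vanish. So let $A$ be the local or henselian local ring at a point over $D$.

The first map is an equivalence by Proposition 6.3. By (M2), $L(A)\to L(B_m)$ is surjective on $H^q$, so its fibre lies in degrees $\le q$. The map from this fibre to the stalk of $\mathbb Z(q)^{\rm mot}_{X,mD}$ has cofibre $N(B_m)[-1]$, which lies in degrees $\ge q+2$. The fibre is therefore the truncation $\tau^{\le q}$. This proves the first assertion.

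Suppose that $D_{\rm red}$ has simple normal crossings, and let $\mathfrak a_i\subset A$ be the ideals of its components through the point. Proposition 6.4 and (6.2) give
$$N(B_m)\simeq\operatorname*{holim}_{T\ne\emptyset}N\Big(A\big/\sum_{i\in T}\mathfrak a_i\Big)=0,$$
because the rings on the right are ind-smooth. So the truncation can be omitted.

Both sites have finite cohomological dimension, so the pro-equivalence induces pro-isomorphisms on hypercohomology. The spectral sequence is that of (M1) for the pairs $(X,mD)$. ∎

## 7. Applications

**Proof of Corollary C.** By the proof of Theorem B, $\{\mathbb Z(q)_{X|mD}/\ell\}$ is pro-equivalent to the sheafification of $\{\operatorname{fib}(L(A)\to L(B_m))/\ell\}$. By Lemma 6.1, including surjectivity on $H^q$, the étale realization identifies this tower with the constant tower $\tau^{\le q}R\pi_*j_!\mu_\ell^{\otimes q}$.

Miyazaki [Mi, Theorems 1.3 and 1.4] proved that the inclusions $z^q(X|mD,\bullet)\subset z^q(X|D,\bullet)$ are quasi-isomorphisms modulo $\ell$. So the first tower is also constant. Taking homotopy limits gives the result. ∎

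**Proof of Corollary D.** For $q=0$ there are no cycles with modulus. So assume $q\ge1$. By the transfer argument of Theorem 5.1, we may also assume that $k$ is infinite.

Take $A=R[t]$ and $I=(t)$, and put $C_m=\operatorname{fib}(L(B_m)\to L(R))$. Theorem 5.1, Proposition 6.3 and homotopy invariance give
$$\{\mathrm{TCH}^q(R,n;m-1)\}\cong\{H^{2q-n}(C_m)\}.\tag{7.1}$$
By Proposition 6.4, $C_m$ is also the relative motivic complex of $(R[t]/t^m,(t))$. We must show that $\{H^i(C_m)\}=0$ for $i\ne q$.

The cotangent complexes $\mathbb L_{B_m/A}=(t^m)/(t^{2m})[1]$ form a pro-zero tower. Hence, for all $j$,
$$\{\Omega^j_A\otimes_AB_m\}\simeq\{\mathrm L\Omega^j_{B_m}\}\simeq\{\Omega^j_{B_m}\}.\tag{7.2}$$

*Characteristic zero.* By (M4) and (7.2),
$$\{C_m\}\simeq\big\{\ker\big(\Omega^{<q}_{B_m}\to\Omega_R^{<q}\big)[-1]\big\}.$$
The untruncated relative de Rham complex is acyclic, by contraction with $t\,\partial/\partial t$. So the right side has cohomology only in degree $q$.

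*Characteristic $p$.* Let $M$ be one of $\Omega^j$, the closed forms $\Omega^j_{\rm cl}$, the exact forms $d\Omega^{j-1}$, or $\Omega^j/d\Omega^{j-1}$, regarded as a module through Frobenius. The natural map
$$\{M(A)\otimes^{\mathrm L}_AB_m\}\to\{\mathrm LM(B_m)\}$$
is a pro-equivalence. For $\Omega^j$ this follows from (7.2). For the others it follows by induction on $j$ from the Cartier sequences
$$0\to\Omega^j_{\rm cl}\to\Omega^j\to d\Omega^j\to0,\qquad0\to d\Omega^{j-1}\to\Omega^j_{\rm cl}\xrightarrow{C}\Omega^j\to0.$$
In the second sequence, the last term has its ordinary module structure.

All these modules $M(A)$ are $t$-torsion-free, so the towers $\{\mathrm LM(B_m)\}$ are pro-discrete. Thus $\{\Gamma_p(B_m)\}$ has no cohomology below degree $q$. By Lemma 6.1, $\{L(B_m)/p\}$ is concentrated in degree $q$, and so is its summand $\{C_m/p\}$. The same follows for $\{C_m/p^r\}$. Hence
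$$\{H^i(C_m)/p^r\}=0\qquad(i\ne q,\ r\ge1).$$

Frobenius acts on $\mathbb Z(q)$, and therefore on $L$, as multiplication by $p^q$. A power of the Frobenius of $B_m$ factors through $R$. So, for each $m$, some $p^r$ kills $H^*(C_m)$. Transition maps into $H^i(C_m)$ then factor through the tower modulo this $p^r$, and vanish once they are long enough. ∎

**Remark.** The identification (7.1) is false for a fixed modulus. The group $\mathrm{TCH}^2(\mathbb F_3,3;1)$ is a module over $\mathbb W_1(\mathbb F_3)=\mathbb F_3$ by [KP2]. The corresponding motivic group is $\mathbb W_4(\mathbb F_3)/V_2\mathbb W_2(\mathbb F_3)\cong\mathbb Z/9$ by [EM, §1.4].
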